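\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\A}{\mathbb A}
\newcommand{\Af}{\mathbb A_{\mathbf f}}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\oo}{\mathfrak o}
\newcommand{\qq}{\mathfrak q}
\newcommand{\cc}{\mathfrak c}
\newcommand{\mm}{\mathbf m}
\newcommand{\nn}{\mathbf n}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
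\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\nd}{\mathrm{nd}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\bs}{\backslash}

\begin{document}

\title[Central values of twisted standard $L$-functions]{On the central values of twisted standard $L$-functions of Hilbert-Siegel cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the standard $L$-function of a tempered cohomological Hilbert-Siegel cusp form of any degree has infinitely many twists by Hilbert newforms of weight two and trivial character which do not vanish at the center. The same follows for regular algebraic self-dual cusp forms on $\GL_n$ for every odd $n\geq3$, and thus for all even symmetric powers of an elliptic curve over $\QQ$ without complex multiplication.
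\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec:1}

Given a cusp form $\Pi$ on $\GL_n$, one would like to find a cusp form $\tau$ on $\PGL_2$ such that $L(\frac12,\Pi\times\tau)\neq0$.
The evaluation of moments has produced such forms for small $n$ (see \cite{XL} for $n=3$ and \cite{BLM} for $n=4$).
In this paper we use the lifting of Ikeda and Yamana \cite{IY} to find them for the standard $L$-functions of Hilbert-Siegel cusp forms, with no restriction on the degree.

Let $F$ be a totally real field of degree $d$, let $\A$ be its ad\`ele ring, and let $Sp_r$ be the symplectic group of rank $r\geq1$.
For an ideal $\cc$ of $F$ and a prime $\qq\nmid\cc$ we write $\cN_{2k}(\cc,\qq)$ for the finite set of cuspidal representations of $\PGL_2(\A)$ generated by Hilbert newforms of parallel weight $2k$ whose conductor divides $\cc\qq$ and is divisible by $\qq$.
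For cuspidal representations $\sigma$ of $Sp_r(\A)$ and $\tau$ of $\PGL_2(\A)$ let $L(s,\sigma\times\tau)$ be the tensor product $L$-function. It has degree $4r+2$ and center $s=\frac12$.

\begin{theorem}\label{thm:11}
Let $\sigma$ be an irreducible cuspidal automorphic representation of $Sp_r(\A)$ which is tempered at every place. Assume that for every real place $v$ the component $\sigma_v$ is a holomorphic discrete series, of lowest weight $\ell_{v,1}\geq\dots\geq\ell_{v,r}>r$.
Let $k$ be an integer such that $1\leq k\leq\ell_{v,r}-r$ for all real $v$.
Then there are an ideal $\cc$ and a set of primes of positive density such that for every $\qq$ in this set some $\tau\in\cN_{2k}(\cc,\qq)$ satisfies
\[L(\tfrac12,\sigma\times\tau)\neq0.\]
\end{theorem}

The value $k=1$ is always allowed. The level of $\sigma$ is arbitrary, and we assume nothing about ordinary primes or the image of a Galois representation.
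Arthur's multiplicity formula turns Theorem \ref{thm:11} into a statement about general linear groups.

\begin{theorem}\label{thm:12}
Let $n\geq2$ and let $\Pi$ be a self-dual cuspidal automorphic representation of $\GL_n(\A)$ of orthogonal type whose infinitesimal character at every real place consists of $n$ distinct integers.
If $4\mid n$ and the central character of $\Pi$ is trivial, assume further that $8\mid dn$.
Let $k\geq1$ be an integer which does not exceed any positive entry of these infinitesimal characters.
Then there are an ideal $\cc$ and a set of primes of positive density such that for every $\qq$ in this set some $\tau\in\cN_{2k}(\cc,\qq)$ satisfies $L(\frac12,\Pi\times\tau)\neq0$.
\end{theorem}

When $n$ is odd, the hypotheses on $\Pi$ say only that it is self-dual and regular algebraic. Section \ref{sec:10} spells out the case of symmetric powers.

Moments give non-vanishing in unbounded degree when the rank of the twist grows with $n$, as in \cite{JN}. The $p$-adic $L$-functions of \cite{AG,DJR,J} give non-vanishing twists by characters of large order, under hypotheses at $p$, by linking the center to a critical value on its right. Such twists are not self-dual. Our twists have rank two and are self-dual. We also link the center to a value on its right, but we do so through a congruence between cusp forms and an Eisenstein series. This use of Eisenstein congruences goes back to Mazur \cite{M}.

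The lifting is what carries such a congruence to $L$-functions of high degree.
Lift a form of weight $k+\frac12$ to $Sp_{2r}$, restrict it to $Sp_r\times Sp_r$, and integrate it against $\sigma$ in both variables.
For a cuspidal eigenform this period can be nonzero only if $L(\frac12,\sigma\times\tau)\neq0$, where $\tau$ is a fixed quadratic twist of the Shimura correspondent.
For an Eisenstein series of character $\omega$ it is the doubling integral \cite{PSR}, which represents $L(k,\sigma\otimes\omega)/L(2k,\omega^2)$.
We take the product of a theta series and an Eisenstein series of weight $k$ whose level contains an auxiliary prime $\qq$ of norm $q$.
The period of this product is $p$-adically bounded independently of $\qq$, whereas the period of its Eisenstein part has the denominator $1-q^{-2k}$.
If $q$ is $p$-adically close to $1$, the cuspidal part must therefore contribute.

Several of the ingredients have antecedents.
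Kohnen \cite{Ko} wrote the lifting of \cite{I1} as a linear map in level one. Lemma \ref{lem:31} is a local form of his formula, and Lemmas \ref{lem:32} and \ref{lem:33} provide substitutes at the primes dividing the level.
The test vectors in Lemma \ref{lem:41}(2) are of the kind used in \cite{BS,ZL}.
The relation between the period and the central value was conjectured by Ikeda \cite{I2}, proved for $r=1$ in level one by Ichino \cite{Ic}, and studied by Atobe \cite{At} on the basis of the Gan-Gross-Prasad conjecture.
We need one implication only, and we prove it in Proposition \ref{prop:62} by adapting the tower argument of Ginzburg \cite{G}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec:2}

\subsection{Notation}
Let $\Af$ be the ring of finite ad\`eles and $\psi$ the character of $\A/F$ which is $e^{2\pi ix}$ at the real places.
At a finite place $v$ we write $\oo_v$, $\varpi_v$, $q_v$ and $\alpha=|\cdot|$ for the integer ring, a prime element, the order of the residue field and the absolute value. We drop $v$ in local discussions.
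We call $v$ \emph{good} if it is odd and unramified over $\QQ$.
The quadratic character attached to $\sqrt t$ is denoted by $\chi^t$, and $N$ is the norm from $F$ to $\QQ$.
Global $L$-functions have no archimedean factors, and a superscript indicates further omitted factors.

Let $\Sym_m$ be the space of symmetric matrices of size $m$. Its nondegenerate and totally positive definite elements form $\Sym_m^\nd$ and $\Sym_m^+$. Put $\xi[a]={}^ta\xi a$, $\psi^\xi(b)=\psi(\tr\xi b)$ and
\[\mm(a)=\begin{pmatrix}a&0\\0&{}^ta^{-1}\end{pmatrix},\qquad
\nn(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad
w_m=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.\]
The elements $\mm(a)\nn(b)$ form the Siegel parabolic subgroup $P_m$ of $Sp_m$.
A \emph{$\xi$-functional} on a representation is a linear form which transforms under $\nn(b)$ by $\psi^\xi(b)$.

From now on $m$ is either $1$ or even. We put $H_m=Sp_m$ for even $m$ and let $H_1$ be the metaplectic double cover of $\SL_2$, with the conventions of \cite{IY}.
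At a good place $\SL_2(\oo)$ is a subgroup of $H_1(F_v)$, and $\Iw$ denotes its subgroup of matrices which are upper triangular modulo $\varpi$.

A modular form $\cF$ of degree $m$ is an automorphic form on $H_m(\A)$ which is holomorphic of some parallel scalar weight. The group $H_m(\Af)$ acts on such forms by right translation.
We write $a(\xi,\cF)$ for the $\xi$th Fourier coefficient of the holomorphic function attached to the restriction of $\cF$ to the real group. It is a $\xi$-functional.

Fix an odd prime $p$ and an isomorphism $\CC\simeq\overline\QQ_p$. Let $\|\cdot\|$ be the resulting $p$-adic absolute value on $\CC$ and $\cO$ its valuation ring. No algebraicity statement will be needed, since every finite set of complex numbers is bounded for $\|\cdot\|$.

\subsection{Degenerate principal series}
Let $v$ be finite and $\lambda$ a character of $F_v^\times$, with $|\lambda|=\alpha^{\re\lambda}$. The space $I_m(\lambda)$ consists of the smooth functions on $H_m(F_v)$, genuine if $m=1$, such that
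\[f(\mm(a)\nn(b)g)=\gamma^\psi(\det a)^m\lambda(\det a)|\det a|^{(m+1)/2}f(g).\]
Here $\gamma^\psi$ is the Weil factor, and $(\gamma^\psi)^m=\chi^{(-1)^{m/2}}$ for even $m$.
For $\xi\in\Sym_m^\nd(F_v)$ set
\[J_\xi(f)=\int_{\Sym_m(F_v)}f(w_m\nn(b))\overline{\psi^\xi(b)}\,db,\qquad
J^*_\xi=\frac{b_m(\lambda)}{L(\frac12,\lambda\chi^{\det\xi})}J_\xi,\]
where $\Sym_m(\oo)$ has volume $1$, $b_1(\lambda)=L(1,\lambda^2)$ and
\[b_m(\lambda)=L\bigl(\tfrac{m+1}2,\lambda\chi^{(-1)^{m/2}}\bigr)\prod_{j=1}^{m/2}L(2j-1,\lambda^2)\qquad(2\mid m).\]
The normalizing factor is finite and nonzero if $\re\lambda>-\frac12$.
The integral is taken over a sufficiently large lattice.
A family of vectors in the spaces $I_m(\lambda\alpha^s)$ is \emph{flat} if its restriction to the maximal compact subgroup is independent of $s$. A single lattice then serves for all $s$.

When $v$ is good and $\lambda$ is unramified, we write $X=\lambda(\varpi)$ in place of $\lambda$, and $f^0\in I_m(X)$ is the spherical vector with $f^0(1)=1$.

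\begin{proposition}\label{prop:21}
Let $\xi\in\Sym_m^\nd(F_v)$.
\begin{enumerate}
\item $J_\xi$ is a basis of the space of $\xi$-functionals on $I_m(\lambda)$, and
\begin{equation}\label{eq:21}
J_\xi(\mm(a)f)=\gamma^\psi(\det a)^m\lambda(\det a)^{-1}|\det a|^{(m+1)/2}J_{\xi[a]}(f).
\end{equation}
\item If $|\re\lambda|<\frac12$, then $A_m(\lambda):=I_m(\lambda)$ is irreducible.
\item If $\lambda^2=\alpha$, then $I_m(\lambda)$ has a unique irreducible submodule $A_m(\lambda)$. Call $\xi$ \emph{excluded} if $\chi^{\det\xi}=\lambda\alpha^{-1/2}$. Then $J_\xi$ vanishes on $A_m(\lambda)$ exactly when $\xi$ is excluded. For even $m$ each irreducible submodule of $I_m(\lambda)/A_m(\lambda)$ has a nonzero $\xi$-functional for some excluded $\xi$.
\item Let $v$ be good and $\lambda$ unramified. Put $j(t)=[\frac12\ord t]$. Then $J_\xi^*(f^0)=0$ unless $\xi\in\Sym_m(\oo)$, in which case
\[J^*_\xi(f^0)=X^{j(\det\xi)}\widetilde F(\xi,X),\qquad 0\neq\widetilde F(\xi,X)\in\ZZ[q^{\pm1/2}][X+X^{-1}].\]
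We have $\widetilde F(\xi,X)=1$ for $\xi\in\GL_m(\oo)$. For $m=1$ the polynomial $\widetilde F(t,X)$ is monic of degree $j(t)$ in $X+X^{-1}$.
\end{enumerate}
\end{proposition}

For the first three parts see \cite{KR} and Propositions 3.1 and 5.1 of \cite{IY}, including the proof of the former. The last part is the theory of the Siegel series. Its symmetry in $X$ is Theorem 4.1 of \cite{I3}, and the polynomial for $m=1$ is written out in Section 10 of \cite{IY}.
We denote by $\Omega_v$ the set of characters which occur in (2) or (3).

\subsection{The Ikeda lifting}
The next statement is Theorems 1.1 and 1.2 of \cite{IY}, combined with Waldspurger's description \cite{W} of the cusp forms on $H_1$. We have absorbed a power of $N(\det\xi)$, which is independent of $m$, into the constants.

\begin{theorem}\label{thm:22}
Let $\tilde\pi$ be an irreducible $H_1(\Af)$-module of cusp forms of weight $k+\frac12$ which is orthogonal to the unary theta series and has no supercuspidal local component.
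Then $\tilde\pi\simeq\otimes'_vA_1(\lambda_v)$ with $\lambda_v\in\Omega_v$, and there is a cuspidal representation $\pi$ of $\PGL_2(\A)$ of weight $2k$ such that $\pi_v\subset\Ind(\lambda_v\boxtimes\lambda_v^{-1})$ for all finite $v$.
Moreover, there are numbers $C_t$ and, for every $m$, an equivariant embedding $i_m$ of $\otimes'_vA_m(\lambda_v)$ into the cusp forms of degree $m$ and weight $k+\frac m2$ such that
\[a(\xi,i_m(\otimes_vf_v))=C_{\det\xi}\prod_vJ^*_\xi(f_v)\qquad(\xi\in\Sym_m^+).\]
The image of $i_1$ is $\tilde\pi$.
\end{theorem}

\subsection{Standard $L$-functions}\label{ssec:24}
We use Arthur's classification \cite{A}, whose remaining prerequisites are supplied by \cite{AGIKMS,HD}.
Let $\sigma$ be as in Theorem \ref{thm:11}. Since it is tempered, it transfers to an isobaric sum of self-dual unitary cuspidal representations of general linear groups, with regular integral infinitesimal character. We define the $L$-functions of $\sigma$ through this transfer. Two consequences will be used.

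First, if $\omega$ is a Hecke character of finite order with $\omega^2\neq1$, then
\begin{equation}\label{eq:22}
L^S(k,\sigma\otimes\omega)\neq0,\infty
\end{equation}
for all $k\geq1$ and all finite sets $S$. For $k=1$ this is the theorem of Jacquet and Shalika \cite{JS}.

Second, there is a continuous representation $\rho:\mathrm{Gal}(\overline F/F)\to\GL_{2r+1}(\overline\QQ_p)$ such that for almost all $v$ it is unramified and
\begin{equation}\label{eq:23}
L(s,\sigma_v)^{-1}=\det(1-q_v^{-s}\rho(\mathrm{Frob}_v)).
\end{equation}
It is the sum of the representations attached to the cuspidal summands by Theorem 2.1.1 of \cite{BLGGT} (see also \cite{Shin}).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Comparison of Jacquet integrals}\label{sec:3}

In this section $v$ is finite, $m$ is even, $\xi\in\Sym_m^\nd(F_v)$ and $t=\det\xi$. We express $J_\xi$ through $J_t$ by rules which are independent of $\lambda$. Let $\cO[H_1]$ be the group ring of $H_1(F_v)$ over $\cO$.

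\subsection{The unramified case}

\begin{lemma}\label{lem:31}
Let $v$ be good and prime to $p$. There is $e(\xi)\in\cO[H_1]$, equal to $1$ if $\xi\in\GL_m(\oo)$, such that $J^*_t(e(\xi)f^0)=J^*_\xi(f^0)$ for all $X$.
\end{lemma}

\begin{proof}
If $\xi$ is not integral, take $e(\xi)=0$. Otherwise put $j=j(t)$. For $i\geq0$ formula \eqref{eq:21} gives
\[J_t^*(\mm(\varpi^{i-j})f^0)=u_iX^j\widetilde F(\varpi^{2i-2j}t,X),\]
where $u_i\in\cO^\times$ is independent of $X$. The last factor is monic of degree $i$ in $X+X^{-1}$. These factors therefore form a basis of $\cO[X+X^{-1}]$, in which we expand $\widetilde F(\xi,X)$.
\end{proof}

\subsection{The Iwahori case}
Let $v$ be good and prime to $p$. The space $I_1(X)^\Iw$ has dimension two. Let $h^X$ be its element whose restriction to $\SL_2(\oo)$ is the characteristic function of $\Iw w_1\Iw$. It is supported in the big cell, and $b\mapsto h^X(w_1\nn(b))$ is the characteristic function of $\oo$.

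\begin{lemma}\label{lem:32}
Let $f(X)\in I_m(X)$ be a flat family with values in $\cO$ on $Sp_m(\oo)$. There are elements $e(\xi)\in\cO[H_1]$ with the following properties.
\begin{enumerate}
\item $J_t(e(\xi)h^X)=J_\xi(f(X))$ for all $X$ and $\xi$.
\item If $X_0\in\Omega_v$ and $h\in A_1(X_0)^\Iw$, then there is $f'\in A_m(X_0)$ such that $J_t(e(\xi)h)=J_\xi(f')$ for all $\xi$. Every element of $Sp_m(\oo)$ which fixes the family $f$ fixes $f'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The vector $\mm(\varpi)h^X$ is supported in the big cell. On $w_1\nn(b)$ it is $X^{-1}$ times a constant in $\cO^\times$ times the characteristic function of $\varpi^2\oo$.
Hence there is an $\cO^\times$-multiple $z$ of $\mm(\varpi)$ such that
\[J_t(z^nh^X)=X^{-n}\qquad\text{whenever }\varpi^{2n}t\in\oo,\]
and $U=q^{-2}\sum_{b\in\oo/\varpi^2}\nn(b)z$ satisfies $Uh^X=X^{-1}h^X$.
Up to a unit, $U$ acts on $\Iw$-fixed vectors as the Hecke operator $\Iw\mm(\varpi)\Iw$. This operator is a unit multiple of the product of the two standard generators of the genuine Iwahori-Hecke algebra. Each generator satisfies a monic quadratic equation over $\cO$ whose constant term is a unit (see \cite{GS}). Thus $U^{-1}$ is also given on $\Iw$-fixed vectors by an element of $\cO[H_1]$.

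Let $\mathbf I$ be the $\CC[X^{\pm1}]$-module spanned by the flat families in $I_m(X)$. It is stable under $Sp_m(F_v)$. For any $f\in\mathbf I$ the function $P_\xi(X)=J_\xi(f(X))$ is a Laurent polynomial. Choose $n\geq0$ with $\varpi^{2n}t\in\oo$ and put
\[e(\xi,f)=z^nU^{-n}P_\xi(U^{-1}).\]
Then $J_t(e(\xi,f)h^X)=P_\xi(X)$. For the family of the lemma the integral defining $P_\xi$ is a finite sum of elements of $\cO[X^{\pm1}]$. So $e(\xi)=e(\xi,f)$ lies in $\cO[H_1]$ and satisfies (1).

To prove (2), put
\[\kappa_t(X)=X^{2j(t)}\frac{L(\frac12,\lambda\chi^t)}{L(\frac12,\lambda^{-1}\chi^t)}.\]
We claim that the standard intertwining operator can be multiplied by a rational function so as to give $M_m(X):I_m(X^{-1})\to I_m(X)$ with
\begin{equation}\label{eq:31}
J_\xi\circ M_m(X)=\kappa_t(X)J_\xi\qquad\text{for all }\xi,
\end{equation}
and that the same holds for $m=1$. Indeed, normalize it to multiply the spherical vector by $b_m(X)/b_m(X^{-1})$. The two sides of \eqref{eq:31} are proportional by uniqueness. For integral $\xi$ they take the same nonzero value on $f^0$, by Proposition \ref{prop:21}(4). The general case follows from \eqref{eq:21}.

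Extend $h$ to a flat family $h(X)$. For generic $X$ the vectors $h^X$ and $M_1(X)h^{1/X}$ are eigenvectors of $U$ with different eigenvalues, so that
\[h(X)=\beta_1(X)h^X+\beta_2(X)M_1(X)h^{1/X}\]
with rational functions $\beta_1,\beta_2$. For $f\in\mathbf I$ define the rational family
\[(Lf)(X)=\beta_1(X)f(X)+\beta_2(X)M_m(X)f(X^{-1}).\]
The map $L$ commutes with $Sp_m(F_v)$, and \eqref{eq:31} yields
\begin{equation}\label{eq:32}
\begin{split}
J_\xi((Lf)(X))&=\beta_1(X)P_\xi(X)+\beta_2(X)\kappa_t(X)P_\xi(X^{-1})\\
&=J_t(e(\xi,f)h(X)).
\end{split}
\end{equation}
The last expression is a Laurent polynomial.
Suppose that $Lf$ has a pole at $X_0$. Applying \eqref{eq:32} to all translates of $f$, we find that its leading coefficient generates a nonzero submodule of $I_m(X_0)$ on which every $J_\xi$ vanishes. This is impossible, as that submodule contains $A_m(X_0)$.

Therefore $f'=(Lf)(X_0)$ is defined. It has the required invariance and Jacquet integrals.
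It remains to check that $f'\in A_m(X_0)$ when $X_0^2=q^{-1}$.
If $\xi$ is excluded, then $J_t$ vanishes on $A_1(X_0)$, so by \eqref{eq:32} $J_\xi$ vanishes on the module $V$ generated by $f'$.
The twisted Jacquet functor is exact, so $V$ has no nonzero $\xi$-functional for excluded $\xi$, and neither has any of its subquotients. Proposition \ref{prop:21}(3) now shows that $V\subset A_m(X_0)$.
\end{proof}

\subsection{The ramified case}
For $\Phi\in C_c^\infty(\Sym_m^\nd(F_v))$ let $f_\Phi\in I_m(\lambda)$ be the vector supported in the big cell for which the Fourier transform of $b\mapsto f_\Phi(w_m\nn(b))$ is $\Phi$. Thus $J_\xi(f_\Phi)=\Phi(\xi)$.

\begin{lemma}\label{lem:33}
Let $v$ be any finite place and $K$ an open compact subgroup of $H_1(F_v)$.
\begin{enumerate}
\item There is a neighborhood of $0$ in $F_v$ such that, for $t$ in it, every $t$-functional on an irreducible supercuspidal representation of $H_1(F_v)$ kills the $K$-fixed vectors.
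\item Given $\Phi$, there is an open compact subgroup $K'$ of $Sp_m(F_v)$ with the following property. For all $\lambda\in\Omega_v$ and $h\in A_1(\lambda)^K$ there is $f'\in A_m(\lambda)^{K'}$ such that $J_\xi(f')=\Phi(\xi)J_{\det\xi}(h)$ for all $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only finitely many supercuspidal representations have nonzero $K$-fixed vectors, and all these vectors are killed by averaging over one large compact subgroup of $\nn(F_v)$. This proves (1).

In (2) we may assume that $h\neq0$. The conductor of $\lambda$ is then bounded in terms of $K$. By \eqref{eq:21} we have $J_{ta^2}(h)=J_t(h)$ for all $a$ in an open subgroup of $\oo^\times$ which depends only on $K$.
Hence $\Phi'(\xi)=\Phi(\xi)J_{\det\xi}(h)$ lies in a finite dimensional subspace of $C_c^\infty(\Sym_m^\nd(F_v))$ which depends only on $K$ and $\Phi$.
Put $f'=f_{\Phi'}$. For a fixed large $n$ it is a linear combination of a fixed finite set of unipotent translates of the vector with support $P_m(F_v)w_mK(\varpi^n)$ fixed by the principal congruence subgroup $K(\varpi^n)$. This gives $K'$.

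Let $V$ be the $\nn(\Sym_m(F_v))$-module generated by the image of $f'$ in $I_m(\lambda)/A_m(\lambda)$. If $\xi\in\Sym_m(F_v)$ is outside the support of $\Phi'$, then $V$ has no nonzero $\xi$-functional. If $\xi$ is in the support, then it is not excluded, so $I_m(\lambda)/A_m(\lambda)$ has no nonzero $\xi$-functional, and neither has $V$. Thus $V=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Local doubling integrals}\label{sec:4}

Put $G=Sp_r$. Let $\iota:G\times G\to Sp_{2r}$ be the embedding which corresponds to block diagonal matrices in the Siegel upper half space. Let $g^\natural$ be the conjugate of $g\in G$ by $\mathrm{diag}[1_r,-1_r]$.
Choose $\delta\in Sp_{2r}(\ZZ)$ whose lower half is
\[\begin{pmatrix}1_r&1_r&0&0\\0&0&1_r&-1_r\end{pmatrix}.\]
The $G\times G$-orbit of $P_{2r}\delta$ is open, and its stabilizer consists of the pairs $(g,g^\natural)$.
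For $f\in I_{2r}(\lambda)$ and a matrix coefficient $c$ of a tempered representation $\sigma_v$ of $G(F_v)$ set
\[Z(f,c)=\int_{G(F_v)}f(\delta\iota(g,1))\overline{c(g)}\,dg.\]
This integral of Piatetski-Shapiro and Rallis \cite{PSR} converges absolutely and depends holomorphically on $\lambda$ for $\re\lambda>-\frac12$. It is defined in the same way at real places. At finite places $G(\oo)$ has volume $1$.

\subsection{The nonarchimedean case}
At a good place let $f^\delta$ be the flat family in $I_{2r}(X)$ whose restriction to $Sp_{2r}(\oo)$ is the characteristic function of the open compact set $P_{2r}(\oo)\delta\iota(G(\oo)\times G(\oo))$. Then $g\mapsto f^\delta(\delta\iota(g,1))$ is the characteristic function of $G(\oo)$. If $c$ is a zonal spherical function, it follows that
\begin{equation}\label{eq:41}
Z(f^\delta,c)=1.
\end{equation}

\begin{lemma}\label{lem:41}
Let $\sigma_v$ be irreducible and tempered, $\omega$ a unitary character of $F_v^\times$, and $s_0>0$. Let $\lambda=\omega\chi^{(-1)^r}\alpha^{s_0}$. Consider the following assertion:
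\begin{itemize}
\item[$(*)$] for every neighborhood $\mathfrak a$ of $0$ in $F_v$ there are a matrix coefficient $c$ and $\Phi\in C_c^\infty(\Sym_{2r}^\nd(F_v))$, supported on $\det\xi\in\mathfrak a$, such that $Z(f_\Phi,c)\neq0$.
\end{itemize}
\begin{enumerate}
\item It holds for all but finitely many unramified $\omega$.
\item It holds if $\sigma_v$ is unramified and $\omega$ is ramified.
\end{enumerate}
\end{lemma}

\begin{proof}
For a scalar $z$, translation by $\iota(\mm(z),\mm(z))$ dilates $\Phi$, and can be compensated by a translation of $c$. We may therefore ignore $\mathfrak a$.
Replace $s_0$ by a variable $s$ with $\re s>0$.
Write
\[g=\nn(x_2)\mm(y)w_r\nn(x_1),\qquad x=\begin{pmatrix}x_1&{}^ty\\y&x_2\end{pmatrix}\in\Sym_{2r}(F_v).\]
Comparing lower halves shows that $\delta\iota(g,1)\in\nn(*)\mm(a)w_{2r}\nn(x)$ with $\det a=\pm\det y$, the sign being independent of $g$. Since $dg$ is proportional to $|\det y|^{-2r-1}dx$, we obtain, up to a nonzero constant,
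\begin{equation}\label{eq:42}
Z(f_\Phi,c)=\int\phi(x)D_s(x)\,dx,\qquad D_s(x)=\omega(\det y)|\det y|^{s-r-1/2}\overline{c(g)},
\end{equation}
where $\phi$ is the function with Fourier transform $\Phi$.

(1) Take $\omega=1$ and $c\neq0$. Let $\Delta(g)=|\det y|^{-1}$ be the absolute value of the determinant of the lower left block of $g$. The square of the $L^2$-norm of $D_s$ is proportional to $\int|c(g)|^2\Delta(g)^{-2s}dg$. We claim that this is finite for small $s>0$.

Put $K=G(\oo)$. For small $s$ the integral $C=\int_K\Delta(u)^{-2s}du$ is finite, because $\Delta$ is the absolute value of a nonzero polynomial function.
The Iwasawa decomposition gives $\int_K\Delta(ug)^{-2s}du=C\,\mathrm{ht}(g)^{-2s}$, where $\mathrm{ht}(g)$ is the largest absolute value of an $r\times r$ minor of the first $r$ columns of $g$.
Let $a$ be diagonal with entries of absolute value at least $1$. Then $\mathrm{ht}(\mm(a)u)\geq|\det a|\,\Delta(w_ru)$ for $u\in K$. So the average of $\Delta^{-2s}$ over $K\mm(a)K$ is at most $C^2|\det a|^{-2s}$.
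By temperedness the supremum of $|c|^2$ on $K\mm(a)K$, multiplied by the volume of this double coset, is bounded by a polynomial in $\log|\det a|$. Summing over $a$ proves the claim.

For such $s$ the Fourier transform of $D_s$ is a nonzero $L^2$-function. As $C_c^\infty(\Sym^\nd_{2r}(F_v))$ is dense in $L^2$, some $\Phi$ makes \eqref{eq:42} nonzero. For this $\Phi$ the integral is a nonzero holomorphic function of $q^{-s}$ on $\re s>0$. It has finitely many zeros on the circle $\re s=s_0$, which proves (1).

(2) The Jacquet module of $\sigma_v$ along $P_r$ is nonzero. Let $\eta$ be an irreducible submodule of it. This is a constituent of an unramified principal series of $\GL_r(F_v)$.
By Casselman's theory of asymptotics \cite[\S4]{Cas} there are $u,u'\in\sigma_v$ and a nonzero matrix coefficient $c_0$ of $\eta$ such that $\langle\mm(y)w_ru,u'\rangle=c_0(y)$ for all $y\in\GL_r(F_v)$ sufficiently close to the zero matrix.

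Since $\omega$ is ramified, the $L$-factors of $\bar\eta\otimes\omega$ and of its contragredient are $1$. Let $\phi_0$ be the Schwartz function on $\mathrm M_r(F_v)$ whose Fourier transform is the characteristic function of a small neighborhood of a suitable invertible matrix. The functional equation of Godement and Jacquet \cite[Theorem 3.3]{GJ} shows that the analytic continuation of
\begin{equation}\label{eq:43}
\int\phi_0(y)\omega(\det y)|\det y|^{s-r-1/2}\overline{c_0(y)}\,dy
\end{equation}
vanishes nowhere.
Put $\phi(x)=1_\Lambda(x_1)\phi_0(y)1_\Lambda(x_2)$ for a lattice $\Lambda\subset\Sym_r(F_v)$. If $\Lambda$ is large, then $\Phi$ is supported on nondegenerate matrices.
Take $c(g)=\langle g\mm(z^{-1})u,\mm(z^{-1})u'\rangle$ with a scalar $z$ close to $0$. Both vectors are then fixed by $\nn(\Lambda)$, and $c(g)=c_0(z^2y)$ on the support of $\phi$. So \eqref{eq:42} is a nonzero multiple of \eqref{eq:43}.
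\end{proof}

\subsection{The archimedean case}
Let $v$ be real. Let $f_v$ be the vector of scalar weight $k+r$ in the representation of $Sp_{2r}(\RR)$ induced from the character $\sgn^{k+r}\alpha^{k-1/2}$ of the determinant. The following argument is well known (cf. \cite{JSL,ZL}).

\begin{lemma}\label{lem:42}
If $\sigma_v$ and $k$ are as in Theorem \ref{thm:11}, then there are an element $D_v$ of the universal enveloping algebra of $Sp_{2r}(\RR)$ and a $K$-finite matrix coefficient $c$ such that $Z(D_vf_v,c)\neq0$.
\end{lemma}

\begin{proof}
Let $V$ be a positive definite quadratic space of dimension $2(k+r)$. The Weil representation gives an intertwining map $\phi\mapsto f_\phi$, $f_\phi(g)=(g\phi)(0)$, from the Schwartz space of $V^{2r}$ to the induced representation. It is $\mathrm O(V)$-invariant and sends the Gaussian to $f_v$.
By the first fundamental theorem of invariant theory, the Gaussian generates all the $\mathrm O(V)$-invariant $K$-finite vectors. Hence $f_\phi$ has the form $D_vf_v$ for every $K$-finite $\phi$.

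Since $\ell_{v,r}\geq k+r>r$, the representation $\sigma_v$ occurs in the Weil representation of $G(\RR)$ on $L^2(V^r)$ by \cite{KV}. Take a nonzero $K$-finite vector $\phi_1$ in a copy of $\sigma_v$. Put $\phi=\phi_1\otimes\bar\phi_1$ and $c(g)=\langle g\phi_1,\phi_1\rangle$. Then $f_\phi(\delta\iota(g,1))$ is a nonzero multiple of $c(g)$, so $Z(f_\phi,c)$ is a nonzero multiple of $\int|c|^2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Holomorphic Eisenstein series}\label{sec:5}

In this section $\mu$ is a Hecke character of finite order such that $\mu^2\neq1$ and $\mu_v=\sgn^k$ for all real $v$. Put $\nu=\mu\alpha^{k-1/2}$.
Let $S$ be a finite set of finite places such that every finite $v\notin S$ is good, prime to $p$ and unramified for $\mu$.

\subsection{Siegel Eisenstein series}
To $f=\otimes_vf_v\in\otimes'_vI_m(\nu_v)$ we attach the vector of weight $k+\frac m2$ at the real places. We extend the product to a flat family in $I_m(\nu\alpha^s)$, except that a component $f_\Phi$ is extended by keeping $\Phi$ fixed. Let $E_m(f)$ be the value of the associated Eisenstein series at $s=0$.

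\begin{lemma}\label{lem:51}
Assume that $m=1$, or that $m$ is even and $f_v=f_\Phi$ for some $v$. Then $E_m(f)$ exists and is a modular form of weight $k+\frac m2$. For $\xi\in\Sym_m^+$
\[a(\xi,E_m(f))=\frac{c_m}{b_m(\nu)}N(\det\xi)^{k-1/2}L(k,\mu\chi^{\det\xi})\prod_vJ^*_\xi(f_v),\]
where $c_m\neq0$ depends only on $F$, $k$ and $m$.
If $m=1$, then $E_1$ is equivariant and $a(0,E_1(f))=f(1)$. If $m$ is even, then $a(\xi,E_m(f))=0$ for $\xi\notin\Sym_m^+$.
\end{lemma}

\begin{proof}
For nondegenerate $\xi$ the $\xi$th Fourier coefficient of the Eisenstein series is the product of the local Jacquet integrals. It is holomorphic at $s=0$ because $\mu\chi^{\det\xi}\neq1$. By \cite{Sh} the archimedean integral vanishes at $s=0$ unless $\xi$ is positive definite, in which case it is a nonzero constant times $(\det\xi)^{k-1/2}e^{2\pi i\tr(\xi Z)}$. This gives the formula.

If $m=1$, the constant term is the sum of the section and its image under the intertwining operator. The finite part of this operator is holomorphic at $s=0$, as $\mu^2\neq1$. Its archimedean part kills the vector of weight $k+\frac12$ there.

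Let $m$ be even and $f_v=f_\Phi$. On the set $g_v=1$ only the big cell contributes to the series. Every Fourier coefficient is then an Euler product with the factor $\Phi(\xi)$, so the degenerate ones vanish for all $s$.
This set has dense image in $Sp_m(F)\bs Sp_m(\A)$. Consequently the series has no pole at $s=0$, and its value there is holomorphic.
\end{proof}

\subsection{A modular form with bounded denominators}\label{ssec:52}
Let $B(\mu_v)$ be the space of smooth functions on $\SL_2(F_v)$ such that $\varphi(\mm(a)\nn(b)g)=\mu_v(a)|a|^k\varphi(g)$. Define $J_t$ on it by the same integral as before.
To $\varphi=\otimes_v\varphi_v$ there corresponds, equivariantly, Hecke's holomorphic Eisenstein series $\cE(\varphi)$ of weight $k$. For totally positive $t$
\begin{equation}\label{eq:51}
a(t,\cE(\varphi))=c\,\frac{N(t)^{k-1}}{L(k,\mu)}\prod_vL(k,\mu_v)J_t(\varphi_v).
\end{equation}
Its constant term is $\varphi+\varphi^\dagger$. Here $\varphi^\dagger=0$ if $k\geq2$, while for $k=1$
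\begin{equation}\label{eq:52}
\varphi^\dagger=c'\,\frac{L(0,\mu)}{L(1,\mu)}\bigotimes_v\frac{L(1,\mu_v)}{L(0,\mu_v)}M_v\varphi_v\in\otimes'_vB(\mu_v^{-1}).
\end{equation}
The constants $c,c'$ depend only on $F$ and $k$, and $L(0,\mu_v)^{-1}M_v$ is the standard intertwining operator with its pole removed.

Let $\vartheta$ be the theta series of weight $\frac12$ attached to the characteristic function $\otimes_v1_{\oo_v}$ and the quadratic form $x^2$. In terms of the Weil representation, $a(t,g\vartheta)=\sum_{x^2=t}(g\cdot\otimes_v1_{\oo_v})(x)$.

For $v\in S$ fix an ideal $\mathfrak b_v$ on which $b\mapsto(w_1\nn(b)1_{\oo_v})(0)$ is a nonzero constant. Let $\varphi_v$ be supported in the big cell with $\varphi_v(w_1\nn(b))=1_{\mathfrak b_v}(b)$.
Given a prime $\qq\notin S$, let $\varphi_\qq$ restrict to the characteristic function of $\Iw w_1\Iw$ on $\SL_2(\oo_\qq)$. At the remaining places let $\varphi_v$ be spherical with $\varphi_v(1)=1$. Put
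\[\cG_\qq=\vartheta\cdot\cE(\varphi),\qquad h_v(g)=(g1_{\oo_v})(0)\varphi_v(g),\qquad h=\otimes_vh_v.\]
Then $\cG_\qq$ has weight $k+\frac12$ and $h_v\in I_1(\nu_v)$. We have $h_\qq=h^X$ with $X=\nu_\qq(\varpi)$, and $h_v=f^0$ for $v\notin S\cup\{\qq\}$. For $v\in S$ the number $J_t(h_v)$ is a nonzero constant for $t$ near $0$.
Define $h^\dagger$ from $\varphi^\dagger$ in the same way. Comparing constant terms, we see that
\begin{equation}\label{eq:53}
\cG_\qq-E_1(h)-E_1(h^\dagger)\quad\text{is a cusp form,}
\end{equation}
where the last series is formed with $\mu^{-1}$ in place of $\mu$.

\begin{lemma}\label{lem:52}
The numbers $\|a(t,g\cG_\qq)\|$ are bounded uniformly in $t\in F$, in $g\in H_1(\Af)$ with trivial components in $S$, and in the primes $\qq\notin S$ for which $L(k,\mu_\qq)\in\cO$.
\end{lemma}

\begin{proof}
By the ultrametric inequality we may treat $g\vartheta$ and $\cE(g\varphi)$ separately.
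Let $v\notin S$, so that $q_v\in\cO^\times$. The Iwasawa decomposition shows that $g_v1_{\oo_v}$ and $g_v\varphi_v$ take values in $\cO$. This disposes of $g\vartheta$.

If moreover $v\neq\qq$, then the factors at $v$ in \eqref{eq:51} and \eqref{eq:52} are values of the normalized spherical Whittaker function and of the spherical vector, and they lie in $\cO$.
At $\qq$ the quantities $J_t(g_\qq\varphi_\qq)$ and $L(0,\mu_\qq)^{-1}M_\qq(g_\qq\varphi_\qq)(1)$ are finite $\cO$-linear combinations of values of $\varphi_\qq$, so the factors at $\qq$ lie in $\cO$ as well.
For $v\in S$ the vector $\varphi_v$ is fixed, and $t\mapsto J_t(\varphi_v)$ is a multiple of the characteristic function of a fractional ideal. Since $S$ contains the places above $p$, the number $\|N(t)\|$ is bounded whenever the coefficient is nonzero.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
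\section{Periods of pullbacks}\label{sec:6}

Let $\phi_1,\phi_2\in\sigma$, and let $D$ be an element of the universal enveloping algebra of $Sp_{2r}(F\otimes\RR)$. For a modular form $\cF$ of degree $2r$ and weight $k+r$ we put
\[\cP(\cF)=\int_{(G(F)\bs G(\A))^2}(D\cF)(\iota(g_1,g_2))\overline{\phi_1(g_1)}\phi_2(g_2^\natural)\,dg_1dg_2.\]

\subsection{Boundedness of the period}
In the next lemma the level of $\cF$ is not bounded.

\begin{lemma}\label{lem:61}
Let $K$ be an open compact subgroup of $G(\Af)$, and $\mathcal X$ a compact subset of $\prod_{v|p}\Sym_{2r}(F_v)$. There is a constant $C$ such that
\[\|\cP(\cF)\|\leq C\sup_\xi\|a(\xi,\cF)\|\]
for all $\cF$ which are fixed by $\iota(K\times K)$ and satisfy $a(\xi,\cF)=0$ for $\xi\notin\mathcal X$.
\end{lemma}

\begin{proof}
Write the variable of $\cF$ as $\left(\begin{smallmatrix}Z_1&z\\{}^tz&Z_2\end{smallmatrix}\right)$. Let $l$ be the degree of $D$. By strong approximation $\cP(\cF)$ depends only on the Taylor polynomial of order $l$ of $\cF$ along $z=0$.
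Let $\mathcal J$ be the space of these Taylor polynomials, for all $\cF$ fixed by $\iota(K\times K)$.
If the Taylor terms of degree less than $j$ vanish, then the term of degree $j$ is a vector valued holomorphic modular form in $(Z_1,Z_2)$ for $(G(F)\cap K)^2$, whose weight depends only on $j$. Hence $\mathcal J$ has finite dimension.

The Fourier coefficients of the Taylor terms are multiples of the finite sums
\[\sum_{R\in\mathrm M_r(F)}Q(R)\,a\left(\begin{pmatrix}T_1&R\\{}^tR&T_2\end{pmatrix},\cF\right),\]
where $T_1,T_2\in\Sym_r(F)$ and $Q$ is a monomial of degree at most $l$ in the real conjugates of the entries of $R$. These linear forms separate the points of $\mathcal J$. Thus $\cP$ is a fixed finite linear combination of them. Each $\|Q(R)\|$ is bounded on $\mathcal X$, and the ultrametric inequality completes the proof.
\end{proof}

\subsection{The period of a cuspidal lift}

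\begin{proposition}\label{prop:62}
Let $\pi$ and $i_{2r}$ be as in Theorem \ref{thm:22}, and put $\tau=\pi\otimes\chi^{(-1)^r}$. If $\cP$ does not vanish on the image of $i_{2r}$, then $L(\frac12,\sigma\times\tau)\neq0$.
\end{proposition}

\begin{proof}
The representation $\tau$ is tempered by \cite{Bl}.
For a cuspidal representation $\sigma'$ of $Sp_n(\A)$ let $Q$ be the standard parabolic subgroup of $Sp_{n+2}$ with Levi factor $\GL_2\times Sp_n$. Let $M(s,\sigma')$ be the global intertwining operator on $\Ind_Q(\tau|\det|^s\boxtimes\sigma')$. On vectors which are spherical outside a large finite set $T$ it is given by
\begin{equation}\label{eq:61}
\frac{L^T(s,\sigma'\times\tau)\,\zeta_F^T(2s)}{L^T(s+1,\sigma'\times\tau)\,\zeta_F^T(2s+1)}\bigotimes_{v\in T}M_v(s).
\end{equation}
We will show that $M(s,\sigma)$ has a pole at $s=\frac12$. This suffices. Indeed, by temperedness the local operators are holomorphic at $s=\frac12$ and the denominator converges absolutely there, while $\zeta_F^T(2s)$ has only a simple pole.

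\emph{Step 1: a residual representation.}
Let $\cI$ be the irreducible cuspidal representation generated by the image of $i_{2r}$. Then
\[L^T(s,\cI\times\tau)=L^T(s,\tau)\prod_{j=0}^{2r-1}L^T(s-r+\tfrac12+j,\tau\times\tau).\]
For $\sigma'=\cI$ the quotient in \eqref{eq:61} therefore has a pole at $s=r+\frac12$. Since the local operators are nowhere zero, the Eisenstein series on $Sp_{2r+2}$ has a pole there. Its residues are square integrable \cite[IV.3.11]{MW}. Let $\cR$ be an irreducible summand of the space they span.

The constant terms of $\cR$ along the proper standard parabolic subgroups other than $Q$ vanish. The constant term along $Q$, restricted to the Levi factor, is a nonzero map
\begin{equation}\label{eq:62}
\cR\to\tau|\det|^{r+1}\boxtimes\cI.
\end{equation}
It is surjective since the target is irreducible.
For almost all $v$ the component $\cR_v$ has the Satake parameter of $I_{2r+2}(\lambda_v\chi^{-1}_v)$, where $\chi^{-1}$ is the character attached to $\sqrt{-1}$. By Proposition \ref{prop:21}(2) it equals this representation. Fix one such $v$.

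\emph{Step 2: Fourier coefficients of $\cR$.}
Write the underlying symplectic space as $W'\oplus W''$, with $W'$ of rank $r+2$ and $W''$ of rank $r$. Let $Y\subset W'$ be a nonzero isotropic subspace. Let $U_Y$ and $U'_Y$ be the unipotent radicals of its stabilizers in $Sp_{2r+2}$ and $Sp(W')$.
Then $U_Y/U'_Y\simeq Y\otimes W''$, and its automorphic characters $\psi_x$ are indexed by $x\in\Hom_F(Y,W'')$. For $\Psi\in\cR$ let $\Psi_x$ be the $\psi_x$-coefficient along $U_Y$.

We claim that $\Psi_x=0$ unless $x(Y)$ is isotropic, and that in the isotropic case $\Psi_x$ is left invariant under $U_x(\A)$. Here $U_x$ is the unipotent radical of the stabilizer of $x(Y)$ in $Sp(W'')$.

We compute the $(U_Y,\psi_x)$-coinvariants of $\cR_v$ by Bruhat theory on the variety of Lagrangian subspaces $\Lambda$. This variety is stratified by $\dim(\Lambda\cap Y)$. The $U_Y$-orbits in a stratum are the fibers of $\Lambda\mapsto(\Lambda\cap Y,\bar\Lambda)$, where $\bar\Lambda$ is the image of $\Lambda\cap Y^\perp$ in $Y^\perp/Y$.
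The image in $Y\otimes(Y^\perp/Y)$ of the stabilizer of $\Lambda$ in $U_Y$ contains $Y\otimes\bar\Lambda$. So an orbit contributes only if $x(Y)\subset\bar\Lambda$, and its contribution has dimension at most one. In particular $x(Y)$ must be isotropic.

In that case $U_x$ stabilizes $\bar\Lambda$. It therefore fixes the point of the orbit which is adapted to a Levi factor containing $Sp(W'')$. Being unipotent, it acts trivially on the contribution of the orbit. Since $U_x(F_v)$ is a union of compact groups, it acts trivially on the whole space of coinvariants.
Thus $\Psi_x$ is left invariant under $U_x(F_v)$. It is also invariant under $U_x(F)$, which fixes $x$. The claim follows by strong approximation.

\emph{Step 3: a square integrable function on $Sp_{r+2}$.}
For $g\in Sp(W')(\A)$ put
\[\Theta(g)=\int_{G(F)\bs G(\A)}\Psi(g,g_2)\phi_2(g_2^\natural)\,dg_2,\qquad G=Sp(W'').\]
The constant term of $\Psi$ along $U'_Y$ is $\sum_x\Psi_x$. As $\sum_x|\Psi_x|$ has moderate growth, we may unfold the integral over each $G(F)$-orbit of $x$. By Step 2 and the cuspidality of $\phi_2$, only $x=0$ survives.
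So the constant term of $\Theta$ along $U_Y'$ is obtained by integrating the constant term of $\Psi$ along $U_Y$.

It follows that $\Theta$ has no nonzero constant term along a proper standard parabolic subgroup of $Sp_{r+2}$ other than $Q$. The square root of the modulus character of this $Q$ is $|\det|^{r+3/2}$. By \eqref{eq:62} the constant term $\Theta_Q$ lies in the space induced from $\tau|\det|^{-1/2}$ and the rapidly decreasing cuspidal functions on $Sp_r$.
By hypothesis and the surjectivity of \eqref{eq:62}, we can choose $\Psi$ so that $\Theta_Q$ pairs nontrivially with some $K$-finite $f_0\in\Ind_Q(\tau|\det|^{1/2}\boxtimes\sigma)$.

The function $\Theta$ has uniform moderate growth, so $\Theta-\Theta_Q$ decreases rapidly on a Siegel set \cite[I.2.12]{MW}. Since the exponent $-\frac12$ is negative, $\Theta$ is square integrable.

\emph{Step 4: the pole.}
Extend $f_0$ to a flat family $f_0(s)$. On the $K$-types of $f_0$ the operator $M(s,\sigma)$ has finitely many poles $s_1,\dots,s_l$ in $\re s>0$, and they are real and simple. Suppose that $\frac12$ is not one of them. Let $\theta_n$ be the pseudo-Eisenstein series attached to
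\[f_n(s)=e^{n(s^2-1/4)}\prod_{j=1}^l(s-s_j)\cdot f_0(s).\]
By unfolding, $\langle\theta_n,\Theta\rangle$ is the pairing of $f_n(\frac12)$ with $\Theta_Q$, up to a constant. It is nonzero and independent of $n$.
On the other hand, we can move the contour in Langlands' formula for $\langle\theta_n,\theta_n\rangle$ to $\re s=0$ without meeting a residue. There $M(s,\sigma)$ is unitary. So $\langle\theta_n,\theta_n\rangle$ is at most a constant times $\int_\RR\langle f_n(iy),f_n(iy)\rangle dy$, which tends to $0$. This contradicts the square integrability of $\Theta$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thm:11}}\label{sec:7}

\subsection{Choice of data}\label{ssec:71}
None of the objects chosen in this subsection depends on the auxiliary prime $\qq$.

Let $S_0$ be a finite set of finite places such that every finite $v\notin S_0$ is good, prime to $p$, unramified for $\sigma$ and $\rho$, and satisfies \eqref{eq:23}. Fix a finite place $u\notin S_0$.
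By the Grunwald-Wang theorem there is a Hecke character $\omega$ of finite order with the following local components:
\begin{itemize}
\item $\omega_v=\sgn^{k+r}$ for real $v$;
\item for $v\in S_0$ the assertion $(*)$ of Lemma \ref{lem:41} holds with $s_0=k-\frac12$;
\item $\omega_u(\oo_u^\times)=\{\pm1\}$ and $\omega_u^2\neq1$.
\end{itemize}
The second condition can be met by Lemma \ref{lem:41}(1). Let $S$ be the union of $S_0$ and the finite places at which $\omega$ ramifies. By Lemma \ref{lem:41}(2) the assertion $(*)$ holds for all $v\in S$. We apply Section \ref{sec:5} to this $S$ and to $\mu=\omega\chi^{(-1)^r}$.

For $v\in S$ let $K_v\subset H_1(F_v)$ be an open compact subgroup fixing $1_{\oo_v}$ and $\varphi_v$. Choose a neighborhood $\mathfrak a_v$ of $0$ on which $J_t(h_v)$ is a nonzero constant and Lemma \ref{lem:33}(1) holds for $K_v$. Take $\Phi_v$ and $c_v$ as in $(*)$ for this neighborhood, and put $\Phi=\prod_{v\in S}\Phi_v$.

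For real $v$ take $D_v$ and $c_v$ as in Lemma \ref{lem:42}. Let $D=\otimes_vD_v$. Let $\phi_1,\phi_2\in\sigma$ be factorizable vectors which are spherical outside $S$ and give the matrix coefficients $c_v$. This defines $\cP$.

For $v\in S$ let $K_v'$ be the group which Lemma \ref{lem:33}(2) attaches to $K_v$ and $\Phi_v$, made small enough to fix $f_{\Phi_v}\in I_{2r}(\nu_v)$ too. Let $K\subset G(\Af)$ be an open compact subgroup whose component at $v\notin S$ is $G(\oo_v)$, and such that $\iota(K\times K)$ projects into $K_v'$ for $v\in S$.

Finally we choose a Hecke operator. Fix $v_1\notin S$ with $\mu_{v_1}(\varpi)^2\neq1$, and write $q_1=q_{v_1}$. Through its action on $f^0\in I_1(X)$, the genuine spherical Hecke algebra at $v_1$ is $\CC[X+X^{-1}]$. Consider the finite set which consists of
\[\pm q_1^{1/2},\qquad\mu_{v_1}(\varpi)^{-1}q_1^{1/2-k},\]
and the parameters at $v_1$ of the cuspidal eigenforms of weight $k+\frac12$ fixed by $\prod_{v\in S}K_v\prod_{v\notin S}\SL_2(\oo_v)$.
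By unitarity these last parameters satisfy $q_1^{-1/2}<|X|<q_1^{1/2}$ or $X^2=q_1^{\pm1}$. So neither $X_E=\mu_{v_1}(\varpi)q_1^{1/2-k}$ nor its inverse is in the set.
Let $\mathsf T$ be a Hecke operator at $v_1$ whose eigenvalue is $1$ at $X_E$ and $0$ on the set.

\subsection{The auxiliary primes}
For $M\geq1$ let $\mathcal Q_M$ be the set of primes $\qq\notin S\cup\{v_1\}$ which satisfy $\omega_\qq(\varpi)=-1$ and split completely in the finite extension $F_M$ of $F$ cut out by a reduction of $\rho$ and the $4p^M$th roots of unity.
Since $F_M$ is unramified at $u$, the inertia group at $u$ contains an element which is trivial on $F_M$ and on which $\omega$ is $-1$. By Chebotarev's theorem $\mathcal Q_M$ has positive density.

Let $\qq\in\mathcal Q_M$ have norm $q$. Then $q\equiv1\pmod{4p^M}$ and $\mu_\qq(\varpi)=-1$. As $p$ is odd, we get
\begin{gather}
L(k,\mu_\qq)=(1+q^{-k})^{-1}\in\cO^\times,\label{eq:71}\\
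L(k,\sigma_\qq\otimes\omega_\qq)^{-1}=\det(1+q^{-k}\rho(\mathrm{Frob}_\qq))\in\cO^\times,\label{eq:72}\\
\|L(2k,\omega_\qq^2)\|=\|1-q^{-2k}\|^{-1}\geq p^M.\label{eq:73}
\end{gather}

\subsection{The lift of $\mathsf T\cG_\qq$}
Let $\qq\in\mathcal Q_M$ and $\Sigma=S\cup\{\qq\}$. For $\xi\in\Sym_{2r}^+$ put $e(\xi)=\prod_{v\notin S}e_v(\xi)$. Here $e_v(\xi)$ is given by Lemma \ref{lem:31} for $v\notin\Sigma$, and $e_\qq(\xi)$ by Lemma \ref{lem:32} applied to $f^\delta$. Almost all the factors are $1$.
For a modular form $\cH$ of weight $k+\frac12$ fixed by
\[K(\qq)=\prod_{v\in S}K_v\times\Iw\times\prod_{v\notin\Sigma}\SL_2(\oo_v)\]
we define
\[A(\xi,\cH)=\Phi(\xi)\,a(\det\xi,e(\xi)\cH).\]
We call a modular form $\cF$ of degree $2r$ and weight $k+r$ a \emph{lift} of $\cH$ if it is fixed by $\iota(K\times K)$, if $a(\xi,\cF)=A(\xi,\cH)$ for $\xi\in\Sym^+_{2r}$, and if its other coefficients vanish. This relation is linear.

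The operator $\mathsf T$ fixes $E_1(h)$ and kills $E_1(h^\dagger)$. By \eqref{eq:53} we can therefore write
\[\mathsf T\cG_\qq=E_1(h)+\sum_i\cH_i.\]
The sum is finite, and each $\cH_i$ is a factorizable $K(\qq)$-fixed vector in an irreducible module $\tilde\pi_i$ of cusp forms on whose spherical vectors at $v_1$ the operator $\mathsf T$ is nonzero.
By the choice of $\mathsf T$, the module $\tilde\pi_i$ is orthogonal to the unary theta series and is not spherical at $\qq$.

\begin{lemma}\label{lem:71}
Each $\cH_i$ has a lift $\cF_i$. There is an ideal $\cc$, supported in $S$ and independent of $\qq$, such that if $\cP(\cF_i)\neq0$, then $L(\frac12,\sigma\times\tau)\neq0$ for some $\tau\in\cN_{2k}(\cc,\qq)$.
\end{lemma}

\begin{proof}
If $\tilde\pi_i$ is supercuspidal at a place, then this place is in $S$. All $A(\xi,\cH_i)$ then vanish by Lemma \ref{lem:33}(1), and we take $\cF_i=0$.

Otherwise Theorem \ref{thm:22} applies, and $\cH_i=i_1(\otimes_vh_v')$ with $h'_v=f^0$ for $v\notin\Sigma$.
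The character $\lambda_\qq$ is unramified, because $h_\qq'$ is fixed by $\Iw$.
Let $f'_v$ be attached to $h_v'$ by Lemma \ref{lem:33}(2) for $v\in S$ and by Lemma \ref{lem:32}(2) for $v=\qq$. Put $f'_v=f^0$ elsewhere. These two lemmas and Lemma \ref{lem:31} show that
\[\cF_i=\prod_{v\in\Sigma}\frac{b_1(\lambda_v)}{b_{2r}(\lambda_v)}\cdot i_{2r}(\otimes_vf'_v)\]
is a lift of $\cH_i$.

If $\cP(\cF_i)\neq0$, then Proposition \ref{prop:62} gives $L(\frac12,\sigma\times\tau)\neq0$ for $\tau=\pi\otimes\chi^{(-1)^r}$.
This representation is unramified outside $\Sigma$. Its conductor at $v\in S$ is bounded in terms of $K_v$, as that of $\lambda_v$ is. Since $A_1(\lambda_\qq)$ is not spherical, we have $\lambda_\qq^2=\alpha$. So $\tau_\qq$ is an unramified twist of the Steinberg representation and has conductor $\qq$.
\end{proof}

\begin{lemma}\label{lem:72}
The series $E_1(h)$ has a lift $\cF_E$, and
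\[\cP(\cF_E)=C_0\,\frac{L(2k,\omega_\qq^2)}{L(k,\sigma_\qq\otimes\omega_\qq)}\]
with a constant $C_0\neq0$ which is independent of $\qq$.
\end{lemma}

\begin{proof}
Let $f\in\otimes'_vI_{2r}(\nu_v)$ have the components $f_{\Phi_v}$ for $v\in S$, $f^\delta$ at $\qq$, and $f^0$ elsewhere. Let $c_S\neq0$ be the product over $v\in S$ of the values of $J_t(h_v)$ on $\mathfrak a_v$.
Lemmas \ref{lem:31}, \ref{lem:32}(1) and \ref{lem:51} show that
\[\cF_E=\frac{c_Sc_1}{c_{2r}}\cdot\frac{b_{2r}^\Sigma(\nu)}{b_1^\Sigma(\nu)}\,E_{2r}(f)\]
is a lift of $E_1(h)$. Here $b_1^\Sigma(\nu)=L^\Sigma(2k,\omega^2)$.

By \cite{PSR} the period of the Siegel Eisenstein series is the product of the local doubling integrals, and the unramified factor at our point is $L(k,\sigma_v\otimes\omega_v)/b_{2r}(\nu_v)$. Analytic continuation and \eqref{eq:41} give
\[\cP(E_{2r}(f))=\frac{L^\Sigma(k,\sigma\otimes\omega)}{b_{2r}^\Sigma(\nu)}\prod_{v|\infty}Z(D_vf_v,c_v)\prod_{v\in S}Z(f_{\Phi_v},c_v).\]
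The local integrals are nonzero and independent of $\qq$. So $\cP(\cF_E)$ is a fixed nonzero multiple of $L^\Sigma(k,\sigma\otimes\omega)/L^\Sigma(2k,\omega^2)$, and the lemma follows from \eqref{eq:22}.
\end{proof}

\subsection{End of the proof}
The form $\cF=\cF_E+\sum_i\cF_i$ is a lift of $\mathsf T\cG_\qq$.
The function $\Phi$ takes finitely many values, $e(\xi)$ has coefficients in $\cO$, and $\mathsf T$ acts through a fixed finite combination of elements of $H_1(F_{v_1})$.
By \eqref{eq:71} and Lemma \ref{lem:52} the numbers $\|a(\xi,\cF)\|$ are therefore bounded independently of $\xi$, $\qq$ and $M$.
They vanish outside the support of $\Phi$, and $S$ contains the places above $p$. So Lemma \ref{lem:61} gives a constant $C_1$, independent of $\qq$ and $M$, such that
\[\|\cP(\cF)\|\leq C_1.\]
On the other hand, Lemma \ref{lem:72}, \eqref{eq:72} and \eqref{eq:73} give
\[\|\cP(\cF_E)\|\geq\|C_0\|\,p^M.\]
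Choose $M$ with $\|C_0\|p^M>C_1$. Then $\sum_i\cP(\cF_i)\neq0$ for every $\qq\in\mathcal Q_M$, and Theorem \ref{thm:11} follows from Lemma \ref{lem:71}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Transfer to general linear groups}\label{sec:8}

We prove Theorem \ref{thm:12}. Let $\chi$ be the central character of $\Pi$, which is at most quadratic, and put $r=[n/2]$.
The representation $\Pi$ is tempered at the real places by Clozel's purity lemma, and at the finite places by \cite{Ca} and base change.
Consider the generic Arthur parameter for $Sp_r$
\[\phi=\begin{cases}\Pi\otimes\chi&\text{if $n$ is odd,}\\ \Pi\boxplus\chi&\text{if $n$ is even.}\end{cases}\]
Its local packets are tempered. At a real place the packet consists of discrete series. It contains the holomorphic one for which the numbers $\ell_{v,i}-i$ are the positive entries of the infinitesimal character of $\Pi_v$. Take this member as $\sigma_v$.

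We claim that members $\sigma_v$ at the finite places can be chosen so that $\sigma=\otimes'_v\sigma_v$ satisfies the multiplicity formula \cite[Theorem 1.5.2]{A}.
If $n$ is odd, the global component group is trivial and any choice will do.

Let $n$ be even. The component group is generated by the element $\epsilon$ which is $-1$ on $\Pi$ and $1$ on $\chi$, and we need $\prod_v\langle\epsilon,\sigma_v\rangle=1$.
If $\chi\neq1$, take a finite place $v$ at which $\Pi$ is unramified and $\chi_v\neq1$. The Satake parameter of $\Pi_v$ is orthogonal of determinant $-1$, so its eigenvalue $1$ has odd multiplicity. The image of $\epsilon$ in the local component group is then nontrivial, and we can adjust the sign at $v$.
If $\chi=1$, then $r$ is even, since $\chi_v=\sgn^r$ for real $v$. The character of a holomorphic discrete series takes alternating signs on the $r$ summands of dimension two of its parameter (see \cite[\S8.5]{CL}). Hence $\langle\epsilon,\sigma_v\rangle=(-1)^{r/2}$ for real $v$. With the trivial character at all finite places the product is $(-1)^{dn/4}=1$. This proves the claim.

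Thus $\sigma$ occurs in the discrete spectrum. Being tempered at infinity, it is cuspidal \cite{Wa}, and Theorem \ref{thm:11} applies to it. Finally,
\[L(s,\sigma\times\tau)=\begin{cases}L(s,\Pi\times(\tau\otimes\chi))&\text{if $n$ is odd,}\\ L(s,\Pi\times\tau)L(s,\tau\otimes\chi)&\text{if $n$ is even,}\end{cases}\]
and all these factors are holomorphic at $s=\frac12$. In the odd case we replace $\tau$ by $\tau\otimes\chi$, enlarge $\cc$ and discard finitely many $\qq$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Translation to classical language}\label{sec:10}

Let $F=\QQ$. All $L$-functions below are normalized to have center $\frac12$.

\begin{corollary}
Let $r\geq1$, and let $L(s,\Pi)$ and $k$ be as in one of the following cases:
\begin{enumerate}
\item $L(s,\Pi)$ is the standard $L$-function of a cuspidal Siegel eigenform of degree $r$, level one and weight $\ell>r$ whose standard Satake parameters have absolute value $1$, and $1\leq k\leq\ell-r$;
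\item $L(s,\Pi)=L(s,g,\Sym^{2r}\otimes\det^{-r})$ for an elliptic newform $g$ of weight $\ell\geq2$ without complex multiplication, and $1\leq k\leq\ell-1$.
\end{enumerate}
Then there is an integer $N_0$ such that for a set of primes $q$ of positive density there is a newform $f$ of weight $2k$, trivial character and level $N_1q$, with $N_1\mid N_0$, which satisfies $L(\frac12,\Pi\times f)\neq0$.
In particular, the number of newforms of weight $2k$, trivial character and level at most $x$ with this property is $\gg x/\log x$.
\end{corollary}

\begin{proof}
The first case is Theorem \ref{thm:11}. In the second case $\Pi$ is a cuspidal representation of $\GL_{2r+1}(\A)$ by Newton and Thorne \cite{NT}. It is self-dual, and its infinitesimal character consists of the integers $j(\ell-1)$ with $|j|\leq r$. So Theorem \ref{thm:12} applies.
\end{proof}

Thus, for an elliptic curve $E$ over $\QQ$ without complex multiplication and every $r\geq1$, there are infinitely many newforms $f$ of weight two and trivial character such that the $L$-function of $\Sym^{2r}E\otimes f$ does not vanish at its center.

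\end{document}
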